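\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\Dc}{\overline{\mathbb D}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Zeros of eigenfunctions on hyperbolic surfaces]{Critical points, common nodal curves and nodal domains of eigenfunctions on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

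\begin{abstract}
We prove that every nonconstant Laplace eigenfunction on a closed hyperbolic surface has finitely many critical points, as conjectured by Jung and Zelditch. More generally, cusp forms of nonzero weight for any lattice in $\PSL_2(\R)$ have isolated zeros. This determines the number of their nodal domains with no genericity assumption. For Hecke cusp forms on the modular group the number is two.

We also prove that two linearly independent eigenfunctions on a closed hyperbolic surface have only finitely many common zeros, apart from closed geodesics across which both are odd. For these surfaces this answers the question of which curves lie in infinitely many nodal sets.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the zero sets of eigenfunctions on a hyperbolic surface and on its unit tangent bundle. Jung and Zelditch \cite{JZ} proved that, for a generic Kaluza--Klein metric on a nontrivial circle bundle over a surface, every eigenfunction that is not invariant under the circle action has two nodal domains. Extensions to higher dimensions are in \cite{JZ2,CJLS}. These results depend on knowing that a complex equivariant eigenfunction vanishes only in codimension two, and they obtain this by perturbing the metric.

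The constant curvature case, where the eigenfunctions are automorphic forms, was left open in \cite{JZ}. In weight one it amounts to the conjecture, stated in the last section of that paper, that an eigenfunction on a closed hyperbolic surface has a finite critical set. As observed there, no local argument can prove this, since rotationally invariant eigenfunctions on a hyperbolic cylinder have circles of critical points.

We prove the conjecture and its analogue in every weight (Theorem \ref{ISO}), and deduce the nodal count (Theorem \ref{COUNT}). The same method gives our main result, Theorem \ref{MAIN}: on a closed hyperbolic surface, a nodal arc that is not geodesic determines the eigenfunction up to a constant factor.

\subsection{Eigenfunctions on the unit tangent bundle}

Let $\D$ be the unit disc with its metric of curvature $-1$, and let $G\cong\PSL_2(\R)$ be its group of orientation-preserving isometries. For a lattice $\Gamma\subset G$, the unit tangent bundle of $X=\Gamma\backslash\D$ is $M=\Gamma\backslash G$. It carries the Kaluza--Klein Laplacian $\Delta_M$, which commutes with the rotation $\partial_\theta$ of the fibers. By a \emph{cusp form of weight $m\in\Z$} we mean a function $F:M\to\C$ with
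\[
\Delta_MF=-\Lambda F,\qquad \partial_\theta F=imF,
\]
which is cuspidal if $\Gamma$ is not cocompact. The classical weight is $2m$. If $X$ is closed, these are simply the equivariant eigenfunctions.

Complex conjugation changes the sign of $m$, so we may take $m\ge0$. Then $F$ is the value on unit vectors of a $\Gamma$-invariant differential $f(z)\,dz^m$ on $\D$, and $F$ vanishes exactly on the fibers over the zeros of $f$. For example, a nonconstant real eigenfunction $\phi$ on a closed surface gives the form $\partial_z\phi\,dz$ of weight one, whose zeros are the critical points of $\phi$.

\subsection{Statement of results}

\begin{theorem}\label{ISO}
Let $\Gamma\subset G$ be a lattice, and let $f\,dz^m$ be a nonzero cusp form of weight $m\ge1$. Then the zeros of $f$ are isolated. In particular, every nonconstant eigenfunction on a closed hyperbolic surface has finitely many critical points.
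\end{theorem}

For such a form, the winding numbers of $F$ along loops in $\{F\ne0\}$ form a subgroup of $\Z$ containing $m$. Let $d(F)$ be its positive generator.

\begin{theorem}\label{COUNT}
Let $F$ be a nonzero cusp form of weight $m\ge1$. Then $\Re F$ has exactly $2d(F)$ nodal domains. This number divides $2m$, whatever the eigenvalue. Moreover:
\begin{enumerate}
\item If $X$ is a closed surface, the nodal set of $\Re F$ is connected. There are exactly two nodal domains if $m=1$, or if some zero of $f$ has index prime to $m$.
\item If $\Gamma=\PSL_2(\Z)$ and $F$ is obtained by raising operators from a Maass or holomorphic Hecke cusp form, there are exactly two nodal domains.
\end{enumerate}
\end{theorem}

For Maass forms, part (2) was proved in \cite{JZ} under the hypothesis that the zeros are isolated. The factor $d(F)$ is needed in general: the $m$th power of a holomorphic $1$-form has $d(F)=m$.

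We turn to pairs of eigenfunctions on a closed surface $X$. A closed geodesic is a \emph{mirror} of an eigenfunction $\phi\neq0$ if the lift of $\phi$ to $\D$ is odd under the reflection in a lift of that geodesic. The reflection is not required to descend to $X$.

\begin{theorem}\label{MAIN}
Let $\phi$ and $\psi$ be linearly independent, nonconstant, real eigenfunctions on a closed hyperbolic surface $X$. Their eigenvalues may be equal or different. Then:
\begin{enumerate}
\item The set $\{\phi=\psi=0\}$ is the union of a finite set and finitely many closed geodesics, each of which is a mirror of both $\phi$ and $\psi$.
\item Every other fiber of the map $(\phi,\psi):X\to\R^2$ is finite.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{PERSIST}
Let $S$ be a smooth embedded arc in a closed hyperbolic surface. The following are equivalent:
\begin{enumerate}
\item two linearly independent eigenfunctions vanish on $S$;
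\item infinitely many linearly independent eigenfunctions vanish on $S$;
\item $S$ is part of a mirror of some eigenfunction.
\end{enumerate}
\end{corollary}

\begin{remark}
Our arguments are qualitative, and give no bound in terms of the eigenvalue for the number of critical points or common zeros. Theorem \ref{MAIN} is proved only for closed surfaces. We do not address the growth of the number of nodal domains in weight zero.
\end{remark}

\subsection{Outline of the proof}

An eigenfunction on $\D$ extends to a function $\phi(p,q)$ on $\D\times\D$ that is holomorphic in $p$ and $\bar q$. A real curve of zeros extends to a complex curve, which must approach the boundary of the bidisc. We study it there.

The key observation is that, although $\phi(p,q)$ need not have a limit as $|q|\to1$, the $1$-form $\partial_p\phi(p,q)\,dp$ does (Proposition \ref{BV}). The limit is a holomorphic $1$-form on $\D$ depending on a point $b\in\partial\D$. Since $\Gamma$-orbits are dense in $\partial\D$, none of these forms vanishes identically. A curve of critical points would force one of them to vanish, and this proves Theorem \ref{ISO}.

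For Theorem \ref{MAIN}, let $u=(\phi,\psi)$. When $p$ and $q$ are far apart, $u(p,q)$ is close to the sum of a function of $p$ and a function of $q$, namely primitives of two boundary forms. A curve on which $u$ is constant therefore converges at infinity to correspondences of the disc that match boundary forms. We show that one of these correspondences is an isometry. Ratner's theory turns it into a symmetry of $u$, and a boundary uniqueness argument shows that the original curve is the graph of such a symmetry.

We now place these results in context. Bourgain and Rudnick \cite{BoR} asked which curves can lie in infinitely many nodal sets, and settled the question on the flat two-torus. On hyperbolic surfaces, Jung \cite{J} treated geodesic circles and closed horocycles; see also \cite{GRS}. Toth and Zelditch \cite{TZ} treat more general curves under dynamical hypotheses, along subsequences of eigenfunctions. Those papers give quantitative restriction bounds, whereas Corollary \ref{PERSIST} is qualitative but covers every curve and every pair of eigenfunctions. The analogous statement fails in integrable systems, as the parallels of the round sphere show; see also \cite{WX}.

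For smooth metrics, an eigenfunction may have infinitely many isolated critical points \cite{BLS}. Gu and Yau \cite{GY} have shown that the number of critical points tends to infinity with the eigenvalue on closed orientable surfaces other than the torus.

The bidisc is the Akhiezer--Gindikin domain of $\D$ \cite{AG}. Continuation of automorphic forms to it was developed by Bernstein and Reznikov \cite{BeR} and by Kr\"otz and Stanton \cite{KS}. Integration along complex characteristics is Vekua's method \cite{V}, and complexified nodal sets are a basic tool in \cite{BoR,TZ}.

\section{Geometric background}\label{BACK}

\subsection{Complexification}

Let $\Omega=\D\times\D$, with complex coordinates $(p,\bar q)$. The diagonal is totally real, so a holomorphic function on $\Omega$ is determined by its restriction to the diagonal. A \emph{curve} will mean a closed irreducible complex analytic subset of $\Omega$ of dimension one. We write $\partial_1$ for the holomorphic derivative in the first argument.

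The Laplacian of $\D$ is $(1-|z|^2)^2\partial_z\partial_{\bar z}$. Let $\phi$ be a solution of $-\Delta\phi=\lambda\phi$ on $\D$, where $\lambda=s(1-s)>0$. By Helgason's theorem \cite[Introduction, Theorem 4.3]{H}, $\phi$ is obtained by applying an analytic functional in $b\in\partial\D$ to the $s$th power of the Poisson kernel. Replacing this kernel by
\[
(1-p\bar q)^s(1-p\bar b)^{-s}(1-\bar qb)^{-s}
\]
extends $\phi$ holomorphically to $\Omega$. The extension satisfies
\begin{equation}\label{PDE}
\partial_p\partial_{\bar q}\,\phi(p,q)=-\frac{\lambda\,\phi(p,q)}{(1-p\bar q)^2}.
\end{equation}
Uniqueness of the extension gives, for $g\in G$ and for an orientation-reversing isometry $\sigma$,
\begin{equation}\label{SYM}
(\phi\circ g)(p,q)=\phi(gp,gq),\qquad (\phi\circ\sigma)(p,q)=\phi(\sigma q,\sigma p),\qquad \bar\phi(p,q)=\overline{\phi(q,p)}.
\end{equation}

\subsection{Raising and lowering operators}

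On differentials of degree $j$, the raising and lowering operators are
\[
\nabla=\partial_z-\frac{2j\bar z}{1-|z|^2},\qquad L=(1-|z|^2)^2\partial_{\bar z}.
\]
They preserve cusp forms and are adjoint up to a constant factor. A cusp form $f$ of positive weight satisfies $\nabla Lf=cf$ for a constant $c$; see \cite[Chapter 2]{B}. So either $Lf=0$ and $f$ is holomorphic, or $c\ne0$ and $f=c^{-1}\nabla(Lf)$. By induction, a nonzero cusp form of weight $m\ge1$ is of one of the two types
\begin{equation}\label{TYPES}
f=\nabla^{m-1}\partial_z\phi,\qquad f=\nabla^{m-j}\vartheta .
\end{equation}
Here $\phi$ is a bounded $\Gamma$-invariant eigenfunction with $\lambda>0$, possibly complex valued, and $\vartheta\,dz^j$ is a $\Gamma$-invariant holomorphic differential with $1\le j\le m$.

\subsection{Facts about the boundary}

Let $P\subset G$ be the stabilizer of the point $1\in\partial\D$. For $z\in\D$, let $h_z$ be the unique element of $P$ with $h_z0=z$. We use the following known facts.

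\smallskip
\noindent\textbf{(F1)} If isometries $g_n$ satisfy $g_n0\to b\in\partial\D$ and $g_n^{-1}0\to\xi\in\partial\D$, then $g_n\to b$ uniformly on compact subsets of $\Dc\setminus\{\xi\}$.

\smallskip
\noindent\textbf{(F2)} Every orbit of a lattice $\Gamma$ in $\partial\D$ is dense. Equivalently, every $P$-orbit in $\Gamma\backslash G$ is dense.

\smallskip
\noindent\textbf{(F3)} There is a compact set $Q\subset\D$ such that $\D\setminus\Gamma Q$ lies in a union of disjoint open horoballs based at the countably many parabolic points of $\Gamma$. Hence a path converging to a nonparabolic point of $\partial\D$ meets $\Gamma Q$ at times arbitrarily close to its end.

\smallskip
\noindent\textbf{(F4)} A bounded holomorphic function on $\D$ has radial limits almost everywhere, and they vanish only on a null set unless the function is zero (Fatou and Riesz). A holomorphic function that extends continuously by zero to a boundary arc vanishes identically.

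\smallskip
\noindent\textbf{(F5)} Let $\Gamma,\tilde\Gamma\subset G$ be lattices. A closed subset of $\Gamma\backslash G\times\tilde\Gamma\backslash G$ that is invariant under the diagonal action of $P$ is invariant under the diagonal action of $G$. This is a special case of the theorem of Shah and Weiss \cite{SW} on epimorphic subgroups, which rests on Ratner's theorems \cite{R}. We use it once, in Proposition \ref{SYMM}.

\section{Boundary values of complexified eigenfunctions}

Put $\ell(p)=\log\big(2/(1-|p|)\big)$.

\begin{proposition}\label{BV}
Let $\phi$ be a bounded eigenfunction on $\D$ with eigenvalue $\lambda>0$. Then on $\Omega$,
\begin{equation}\label{GROWTH}
|\phi(p,q)|\le C\big(1+\dist(p,q)\big),\qquad (1-|p|^2)|\partial_p\phi|+(1-|q|^2)|\partial_{\bar q}\phi|\le C.
\end{equation}
The function $\partial_p\phi$ extends continuously to $\D\times\Dc$. If $|p-1|\ge\delta$ and $|q-1|\le\varepsilon\le\delta/2$, then
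\begin{equation}\label{HOLDER}
|\partial_1\phi(p,q)-\partial_1\phi(p,1)|\le C_\delta\,\varepsilon^{1/2}\,\ell(p).
\end{equation}
The constants depend on $\phi$ only through $\lambda$ and $\sup_\D|\phi|$.
\end{proposition}

\begin{proof}
Let $a(r)$ be the supremum of $|\phi(p,q)|$ over $\dist(p,q)\le r$. Let $N(r)$ be the supremum, over the same set, of the larger of $(1-|p|^2)|\partial_p\phi|$ and $(1-|q|^2)|\partial_{\bar q}\phi|$. These quantities do not change when $\phi$ is replaced by $\phi\circ g$.

They are finite. Indeed, restriction to the diagonal is a continuous bijection from the Fr\'echet space of holomorphic solutions of \eqref{PDE} onto that of eigenfunctions on $\D$. By the open mapping theorem, $\phi$ and its derivatives are bounded on each compact subset of $\Omega$ by a multiple of $\sup_\D|\phi|$. Now apply this to all $\phi\circ g$.

To estimate $a$ and $N$ we may take $p=0$. Equation \eqref{PDE} then reads $\partial_{\bar q}\partial_p\phi(0,q)=-\lambda\phi(0,q)$. Along a radius we have $|q|=\tanh(\rho/2)$, so $|dq|\le2e^{-\rho}d\rho$. Integrating, and then exchanging the roles of $p$ and $\bar q$, we get
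\[
N(r)\le N(0)+2\lambda\int_0^ra(\rho)e^{-\rho}\,d\rho .
\]
Integrating $\partial_{\bar q}\phi(0,q)$ along a radius gives $a(r)\le a(0)+rN(r)/2$. Since $\rho e^{-\rho}$ is integrable, Gronwall's inequality shows that $N$ is bounded. This proves \eqref{GROWTH}.

By \eqref{PDE} and \eqref{GROWTH},
\begin{equation}\label{MIXED}
|\partial_{\bar q}\partial_p\phi(p,q)|\le C\,\frac{\ell(p)+\ell(q)}{|1-p\bar q|^2}.
\end{equation}
Suppose that $|q-1|\le\varepsilon$. The segment from $q$ to $1-\varepsilon$ has length at most $2\varepsilon$, and the integral of $\ell$ along it is $O(\varepsilon\log(2/\varepsilon))$. If $|p-1|\ge\delta\ge2\varepsilon$, the denominator in \eqref{MIXED} is at least $\delta^2/4$ on this segment. Hence $\partial_1\phi(p,q)$ differs from $\partial_1\phi(p,1-\varepsilon)$ by at most $C_\delta\varepsilon^{1/2}\ell(p)$. This gives the limit at $q=1$ and the bound \eqref{HOLDER}. The same estimate for rotations of $\phi$ gives continuity on $\D\times\Dc$.
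\end{proof}

\begin{definition}
An \emph{extended form of degree $m$} for a lattice $\Gamma$ is a continuous function $f$ on $\D\times\Dc$ that is holomorphic on $\Omega$ and satisfies
\[
f(\gamma p,\gamma q)\,\gamma'(p)^m=f(p,q),\qquad\gamma\in\Gamma .
\]
Note that $(1-|p|^2)^m|f(p,q)|$ is then $\Gamma$-invariant.
\end{definition}

\begin{lemma}\label{EXT}
Every cusp form of weight $m\ge1$ is the restriction to the diagonal of an extended form of degree $m$.
\end{lemma}

\begin{proof}
For $\partial_z\phi$ this is Proposition \ref{BV}. For a holomorphic differential, take $f(p,q)=\vartheta(p)$. The raising operator extends to $\partial_p-2j\bar q/(1-p\bar q)$, which preserves continuity on $\D\times\Dc$ by Cauchy's estimates in $p$. The transformation law passes from the diagonal to $\Omega$, and then to the boundary. Now use \eqref{TYPES}.
\end{proof}

\begin{lemma}\label{NONVAN}
Let $f\neq0$ be an extended form of degree $m$.
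\begin{enumerate}
\item For every $b\in\partial\D$, the holomorphic function $f(\cdot,b)$ is not identically zero.
\item Let $(p_t,q_t)$, $0\le t<1$, be a path in $\Omega$. Suppose that $p_t$ tends to a nonparabolic point $\xi\in\partial\D$, and that $q_t$ tends to a point of $\Dc\setminus\{\xi\}$. Then $(1-|p_t|^2)^mf(p_t,q_t)$ does not tend to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f(\cdot,b)=0$, then $f(\cdot,\gamma b)=0$ for all $\gamma\in\Gamma$. By (F2) and continuity, $f$ vanishes on $\D\times\partial\D$. The maximum principle in $q$ gives $f=0$. This proves (1).

For (2), use (F3) to choose $t_n\to1$ and $\gamma_n\in\Gamma$ with $\gamma_np_{t_n}\in Q$. Let $t_n'>t_n$ be the first time at which $\dist(p_{t_n},p_t)=1$. The continua $\gamma_n\{p_t:t_n\le t\le t_n'\}$ lie in a fixed compact subset of $\D$. Along a subsequence they converge to a continuum $Y$ that is not a point, and $\gamma_n0\to b\in\partial\D$. Since $\gamma_n^{-1}0\to\xi$, (F1) shows that $\gamma_nq_t\to b$ uniformly for $t\ge t_n$. If the expression in (2) tended to $0$, invariance and continuity would give $f(\cdot,b)=0$ on $Y$. This contradicts (1).
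\end{proof}

\section{Zeros of cusp forms}

\begin{lemma}\label{FATOU}
Every curve $Z\subset\Omega$ contains a path $(p_t,q_t)$ converging to a pair $(p_*,q_*)\in\Dc\times\Dc$ with the following properties: $p_*\ne q_*$, at least one of them lies on $\partial\D$, and neither is parabolic.
\end{lemma}

\begin{proof}
The normalization of $Z$ carries a nonconstant bounded holomorphic function, so its universal cover is a disc. On this disc $p$ and $\bar q$ are bounded holomorphic functions, and they have limits along almost every radius.

Such a limit is never a point of $\Omega$. Otherwise the image of the radius would converge in the normalization, because the normalization map is proper with finite fibers. Its lift to the universal cover would then converge in the open disc, which a radius does not do.

Finally, apply (F4) to $1-p\bar q$, and to $p-\xi$ and $\bar q-\bar\xi$ for each parabolic point $\xi$. None of these functions vanishes in the disc, so almost every radius has the required properties.
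\end{proof}

\begin{proposition}\label{COPRIME}
Let $f$ and $e$ be nonzero extended forms for $\Gamma$. Then the holomorphic functions $f(p,q)$ and $\overline{e(q,p)}$ have only isolated common zeros in $\Omega$.
\end{proposition}

\begin{proof}
Otherwise both vanish on a curve. Take the path given by Lemma \ref{FATOU}. If $p_*\in\partial\D$, the identity $f(p_t,q_t)=0$ contradicts Lemma \ref{NONVAN}(2). If $q_*\in\partial\D$, the identity $e(q_t,p_t)=0$ does.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ISO}]
Extend $f$ by Lemma \ref{EXT}. A zero of $f$ on the diagonal is a common zero of $f(p,q)$ and $\overline{f(q,p)}$, so it is isolated by Proposition \ref{COPRIME}. For the last statement take $f=\partial_z\phi$, after passing to the orientable double cover if necessary.
\end{proof}

\section{The number of nodal domains}

Once the zeros are known to be isolated, the count is topological. The argument below is a variant of those in \cite{JZ,CJLS} that does not need a regular zero.

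\begin{proof}[Proof of Theorem \ref{COUNT}]
By Theorem \ref{ISO}, the zero set of $F$ is a locally finite union of circles in the $3$-manifold $M$. Hence $M_0=\{F\ne0\}$ is connected. The map $F/|F|:M_0\to S^1$ is a fiber bundle, since rotation through $\theta$ multiplies it by $e^{im\theta}$. By the homotopy exact sequence, its fiber has $d(F)$ components. The sets $\{\Re F>0\}$ and $\{\Re F<0\}$ are the preimages of two open half circles, so each has $d(F)$ components. The winding number along a circle orbit is $m$, so $d(F)$ divides $m$.

(1) A small loop around a zero of $f$, lifted by a local section, has winding number equal to the index of that zero. So $d(F)$ divides every index. Since the $m$th power of the canonical bundle has nonzero degree, $f$ has a zero. The nodal set consists of the fibers over the zeros and of the preimage of $\{\pm i\}$ under $F/|F|$. Each component of this preimage is a covering space of the connected surface $X\setminus\{f=0\}$, so its closure meets every fiber over a zero. The nodal set is therefore connected.

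(2) We use the upper half-plane, where $\nabla=\partial_z-ij/y$ in degree $j$. A Hecke cusp form has nonzero first Fourier coefficient. In the Maass case, the terms of frequency $1$ and $-1$ are multiples of $e^{2\pi iz}(1+O(1/y))$ and $e^{-2\pi i\bar z}(1+O(1/y))$, with expansions that may be differentiated. The second exponential is annihilated by $\partial_z$, and the remaining terms decay faster. In both cases of \eqref{TYPES} we obtain
\[
f(z)=c\,e^{2\pi iz}\big(1+O(1/y)\big),\qquad c\ne0,\quad y\to\infty .
\]
Thus $F$ winds once along a high closed horocycle equipped with its upward unit normal, and $d(F)=1$.
\end{proof}

\section{Boundary forms of a pair of eigenfunctions}\label{PAIR}

From now on $\Gamma$ is cocompact, and $\phi,\psi$ are as in Theorem \ref{MAIN}, with eigenvalues $\lambda,\mu>0$. We may assume that $X$ is orientable. Write $u=(\phi,\psi)$, both for the pair on $\D$ and for its extension $\Omega\to\C^2$.

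For $g\in G$, define the holomorphic map $A_g=(A_g^1,A_g^2):\D\to\C^2$ by
\[
A_g(0)=0,\qquad A_g'(z)=\partial_1(u\circ g)(z,1).
\]
Thus $dA_g$ is the pullback by $g$ of the boundary form $\partial_1u(p,b)\,dp$ at $b=g(1)$. The map $A_g$ depends only on the coset $\Gamma g$, and it depends continuously on this coset in the topology of locally uniform convergence. The family of all $A_g$ is therefore compact. For $z\in\D$,
\begin{equation}\label{LEAF}
A_{gh_z}(\zeta)=A_g(h_z\zeta)-A_g(z).
\end{equation}

\begin{lemma}\label{INDEP}
For every $g\in G$, the functions $(A_g^1)'$ and $(A^2_g)'$ are linearly independent over $\C$. Moreover, there is $c_0>0$ with the following property. For every $g$ and every path in $\D$ whose endpoints are at distance at least $1$, the image of the path under $A^1_g$ has Euclidean length at least $c_0$.
\end{lemma}

\begin{proof}
A nontrivial complex combination $\chi$ of $\phi$ and $\psi$ is nonzero and has mean zero. It is therefore not antiholomorphic on the closed surface $X$, and $\partial_1\chi$ is a nonzero extended form. Lemma \ref{NONVAN}(1) gives the independence.

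For the second statement, \eqref{LEAF} lets us assume that the path starts at $0$, and we stop it when it first reaches distance $1$. If no $c_0$ existed, compactness would give a $g$ and a nondegenerate continuum on which $A^1_g=0$. This is impossible, since $A^1_g$ is not constant.
\end{proof}

Call $g$ \emph{regular} if $(A^1_g)'$ and $(A^2_g)'$ have no common zero in $\D$.

\begin{proposition}\label{REG}
There exists a regular element $g\in G$.
\end{proposition}

\begin{proof}
In this proof we use the variable $\omega=\bar q$, and we put $f(p,\omega)=\partial_p\phi$ and $e(p,\omega)=\partial_p\psi$. Suppose that $f(\cdot,\omega)$ and $e(\cdot,\omega)$ have a common zero for every $\omega\in\partial\D$.

\smallskip
\noindent\emph{Step 1: a common branch of zeros.} By Baire's theorem there are an arc of $\partial\D$ and a number $\rho'<1$ such that, for each $\omega$ in the arc, there is a common zero with $|p|\le\rho'$. Fix $\omega_0$ inside the arc. By Lemma \ref{NONVAN}(1) we can choose $\rho\in(\rho',1)$ so that $fe(\cdot,\omega_0)$ has no zero on $|p|=\rho$.

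Let $U$ be the intersection of $\Dc$ with a small disc about $\omega_0$. For $\omega\in U$, the zeros of $f$ and of $e$ in $|p|<\rho$ are the roots of two monic polynomials. Their coefficients are continuous on $U$ and holomorphic inside. The resultant vanishes on a boundary arc, so it vanishes on $U$ by (F4).

Consider the product of the two polynomials. Its number of distinct roots is the size of the largest nonzero leading minor of the Hankel matrix of its power sums. By (F4), the largest such minor that is not identically zero is nonzero at some point of the arc. Moving $\omega_0$ to this point and shrinking $U$, we may assume that the number of distinct roots is constant on $U$. By Rouch\'e's theorem, the roots are then continuous on $U$, holomorphic inside, and of constant multiplicity in each of the two polynomials. One of them, say $\varpi(\omega)$, is a common root throughout $U$.

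\smallskip
\noindent\emph{Step 2: the branch is impossible.} All functions are now evaluated at $(\varpi(\omega),\omega)$. Differentiating $f=e=0$ and using \eqref{PDE}, we find
\begin{equation}\label{SLOPE}
f_p\,\varpi'=\frac{\lambda\phi}{(1-\varpi\omega)^2},\qquad e_p\,\varpi'=\frac{\mu\psi}{(1-\varpi\omega)^2}.
\end{equation}
If $\varpi$ is a multiple root of $f$, then $\phi=0$ along the branch. Since $\partial_p\phi=0$ there, $\partial_\omega\phi=0$ there as well. As $\phi$ is real, $\partial_{\bar q}\phi(p,q)=\overline{\partial_1\phi(q,p)}$, and we contradict Proposition \ref{COPRIME}. The same applies to $e$.

So $f_p$ and $e_p$ are nonzero along the branch, up to the boundary. By \eqref{SLOPE},
\[
\phi=\kappa\psi,\qquad\text{where }\ \kappa=\frac{\mu f_p}{\lambda e_p}\ \text{ is continuous on }U .
\]
Near $\omega_0$, the functions $\phi$ and $\psi$ are $O(\ell(\omega))$ by \eqref{GROWTH}, and so is $\varpi'$ by \eqref{SLOPE}. So are $f_{p\omega}$ and $e_{p\omega}$, by \eqref{MIXED} and Cauchy's estimates. Hence $\kappa'=O(\ell(\omega))$. Differentiating $\phi=\kappa\psi$ along the branch, where $\partial_p\phi=\partial_p\psi=0$, gives
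\[
\partial_\omega\phi-\kappa\,\partial_\omega\psi=\kappa'\psi=O(\ell(\omega)^2).
\]
Put $\kappa_0=\kappa(\omega_0)$. Since $(1-|\omega|^2)\partial_\omega\psi$ is bounded, it follows that
\[
(1-|\omega|^2)\big(\partial_\omega\phi-\kappa_0\,\partial_\omega\psi\big)\to0\qquad\text{as }\omega\to\omega_0 .
\]
Take complex conjugates. For the nonzero extended form $\partial_1(\phi-\bar\kappa_0\psi)$, and the path $(\bar\omega,\varpi(\omega))$ with $\omega\to\omega_0$ radially, this contradicts Lemma \ref{NONVAN}(2).
\end{proof}

\section{Level curves at infinity}

Fix $a\in\C^2$ and a curve $Z\subset\Omega$ on which $u=a$. Our goal in this section and the next is the following statement.

\begin{theorem}\label{GRAPH}
There is an orientation-reversing isometry $\sigma$ of $\D$ such that $u\circ\sigma=-u$ and $Z=\{(p,\sigma p):p\in\D\}$.
\end{theorem}

\subsection{Limit frames}

For $p\ne q$, let $g(p,q)\in G$ be the element that sends $0$ to $p$ and a point of $(0,1)$ to $q$. It represents the unit vector at $p$ that points to $q$. Let $\K\subset(\Gamma\backslash G)^2$ be the set of all limits of
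\[
\big(\Gamma g(p_n,q_n),\ \Gamma g(q_n,p_n)\big),\qquad (p_n,q_n)\in Z,\quad\dist(p_n,q_n)\to\infty .
\]
This set is compact, and it is nonempty by Lemma \ref{FATOU}.

\begin{definition}
A \emph{model curve} for $(g,g')\in G^2$ is a curve $E\subset\Omega$ such that, for all $(z,z')\in E$,
\begin{equation}\label{MODEL}
A_g(z)+\overline{A_{g'}(z')}=0\qquad\text{and}\qquad(\Gamma gh_z,\Gamma g'h_{z'})\in\K .
\end{equation}
\end{definition}

\begin{lemma}\label{EXIST}
If $(\Gamma g,\Gamma g')\in\K$, then $(g,g')$ has a model curve.
\end{lemma}

\begin{proof}
Choose $(p_n,q_n)$ as in the definition of $\K$, and put $g_n=g(p_n,q_n)$ and $g_n'=g(q_n,p_n)$. Then $g_n^{-1}g_n'$ and its inverse both tend to the constant $1$, locally uniformly on $\D$. Let
\[
V_n(z,z')=u(g_nz,g_n'z')-a .
\]
We have $V_n(0,0)=0$ and $\partial_zV_n=\partial_1(u\circ g_n)(z,g_n^{-1}g_n'z')$, which tends to $A_g'(z)$ by Proposition \ref{BV}. The derivative in $\bar z'$ is treated in the same way, using $u(p,q)=\overline{u(q,p)}$. Thus, locally uniformly,
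\[
V_n\to V,\qquad V(z,z')=A_g(z)+\overline{A_{g'}(z')} .
\]

The curves $Z_n=\{(z,z'):(g_nz,g_n'z')\in Z\}$ are connected and noncompact, and they contain the origin. Along a subsequence they converge, as closed sets, to a set $Y$ that contains a nondegenerate continuum. Every point of $Y$ satisfies \eqref{MODEL}. For the second condition, note that $g(z_n,y_n)\to h_z$ when $z_n\to z$ and $y_n\to1$.

The critical points of the first component $V^1$ are isolated, so $Y$ contains a noncritical point. Near any noncritical point of $Y$, and for large $n$, the zero set of $V_n^1$ is one smooth sheet, which converges to that of $V^1$. This sheet meets $Z_n$, so it is contained in $Z_n$. Hence $Y$ is both open and closed in the noncritical part of $\{V^1=0\}$. It therefore contains an irreducible component of $\{V^1=0\}$.
\end{proof}

\begin{lemma}\label{LIFT}
Each of the two projections from a model curve $E$ to $\D$ has dense image. If $E$ is smooth and a projection has no critical point, then that projection is bijective.
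\end{lemma}

\begin{proof}
Neither projection is constant, by \eqref{MODEL} and Lemma \ref{INDEP}. Consider the projection to $z$, defined on the normalization of $E$. Let $z(t)$, $0\le t\le1$, be a polygonal path that avoids its countably many critical values, and let $(z(t),z'(t))$ be a lift defined on $[0,t_0)$.

By \eqref{MODEL}, the path $A^1_{g'}(z'(t))$ has finite length. By Lemma \ref{INDEP}, $z'(t)$ stays in a compact subset of $\D$. The lift therefore has a cluster point over $z(t_0)$. The projection is a local homeomorphism there, so the lift continues. Thus every such path lifts from any given initial point.

It follows that the image omits at most countably many points. If there is no critical point, the projection is a covering of the disc by a connected surface, hence a bijection. The other projection is treated in the same way.
\end{proof}

\subsection{A symmetry at infinity}

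Write $\iota(z)=\bar z$.

\begin{proposition}\label{SYMM}
There exist $g,g'\in G$ with $(\Gamma g,\Gamma g')\in\K$ and $(A^1_g)'(0)\ne0$, such that the isometry $\sigma=g'\iota g^{-1}$ satisfies $u\circ\sigma=-u$.
\end{proposition}

\begin{proof}
\emph{Step 1: a model curve that is a graph.} By Lemmas \ref{EXIST} and \ref{LIFT}, the first projection of $\K$ contains a dense subset of a $P$-orbit. By (F2) it is all of $\Gamma\backslash G$. So by Proposition \ref{REG} there is a pair $(\Gamma g,\Gamma g')\in\K$ with $g$ regular. Let $E$ be a model curve for it.

At each point of $E$, one of the two equations in \eqref{MODEL} can be solved locally for $z$. Hence $E$ is smooth, and its projection to $z'$ has no critical point. By Lemma \ref{LIFT}, $E$ is the graph $z=\tau(z')$ of an antiholomorphic map $\tau:\D\to\D$.

Such a graph can be recentered. Given points $y_k\in\D$, put
\[
\tau_k=h_{\tau(y_k)}^{-1}\circ\tau\circ h_{y_k},\qquad\text{so that }\tau_k(0)=0 .
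\]
By \eqref{LEAF}, the graph of $\tau_k$ is a model curve for $(gh_{\tau(y_k)},g'h_{y_k})$. Along a subsequence both cosets converge, and $\tau_k$ converges to an antiholomorphic self-map of $\D$. Since $\K$ is closed, the graph of the limit is again a model curve. We recenter twice, keeping the same letters for the limits.

\smallskip
\noindent\emph{Step 2: the graph of an isometry.} By (F2), we can choose $y_k$ so that $\Gamma g'h_{y_k}$ tends to the coset of a regular element. After recentering, $g'$ is regular. Differentiating $A_g\circ\tau=-\overline{A_{g'}}$ shows that $\tau$ has no critical point. By Lemma \ref{LIFT} it is bijective, so it is an orientation-reversing isometry.

Next let $y_k$ tend to a boundary point different from $1$ and from $\tau^{-1}(1)$. The maps $h^{-1}_{\tau(y_k)}$ fix $1$, so (F1) shows that $\tau_k(1)=h_{\tau(y_k)}^{-1}(\tau(1))\to1$. The limit isometry fixes $0$ and $1$ and reverses orientation. Hence it is $\iota$, and we have found $g,g'$ with
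\begin{equation}\label{MATCH}
A_g(z)=-\overline{A_{g'}(\bar z)}\quad\text{and}\quad(\Gamma gh_z,\Gamma g'h_{\bar z})\in\K\qquad\text{for all }z\in\D .
\end{equation}
Replacing $(g,g')$ by $(gh_z,g'h_{\bar z})$ for a suitable $z$, we also have $(A^1_g)'(0)\ne0$.

\smallskip
\noindent\emph{Step 3: the isometry is a symmetry.} Let $\sigma=g'\iota g^{-1}$ and $\tilde u=-u\circ\sigma$. This pair of eigenfunctions is invariant under the lattice $\tilde\Gamma=\sigma^{-1}\Gamma\sigma$. Define $\tilde A$ from $\tilde u$ as $A$ was defined from $u$. By \eqref{SYM},
\[
(\tilde u\circ g)(p,q)=-\overline{(u\circ g')(\bar p,\bar q)},
\]
so \eqref{MATCH} says that $\tilde A_g=A_g$.

The set of pairs $(\Gamma k,\tilde\Gamma\tilde k)$ with $A_k=\tilde A_{\tilde k}$ is closed. By \eqref{LEAF} it is invariant under the diagonal action of $P$. By (F5), $A_k=\tilde A_k$ for every $k\in G$. In other words, $\partial_1u=\partial_1\tilde u$ on $\D\times\partial\D$, and hence on $\Omega$ by the maximum principle. Each component of $u-\tilde u$ is then real and antiholomorphic on $\D$, so it is constant. Its eigenvalue is positive, so it is zero.
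\end{proof}

\section{Proof of Theorem \ref{MAIN}}

We have found a symmetry whose graph is close to $Z$ at a point near infinity. It remains to show that the two curves coincide.

\begin{proof}[Proof of Theorem \ref{GRAPH}]
\emph{Step 1: coordinates.} Take $g,g',\sigma$ from Proposition \ref{SYMM}. There are points $(p_n,q_n)\in Z$ with $\dist(p_n,q_n)\to\infty$, and elements $\gamma_n,\gamma_n'\in\Gamma$, such that the frames $g_n=g(p_n,q_n)$ and $g'_n=g(q_n,p_n)$ satisfy $\gamma_ng_n\to g$ and $\gamma_n'g_n'\to g'$. Put
\[
\sigma_n=\gamma_n'^{-1}\sigma\gamma_n,\qquad\iota_n=g_n'^{-1}\sigma_ng_n,\qquad s_n=g_n^{-1}\sigma_ng_n,\qquad v_n=u\circ g_n .
\]
Then $u\circ\sigma_n=-u$, $v_n\circ s_n=-v_n$, and $\iota_n\to\iota$. Since $s_n=g_n^{-1}g_n'\iota_n$, both $s_n(0)$ and $s_n^{-1}(0)$ tend to $1$. By (F1),
\begin{equation}\label{CONTRACT}
s_n\to1\quad\text{and}\quad s_n^{-1}\to1\qquad\text{uniformly on compact subsets of }\Dc\setminus\{1\}.
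\end{equation}

The function
\[
W_n(z,y)=v_n(z,s_ny)-a
\]
is holomorphic in $(z,y)\in\D\times\D$. It vanishes on the irreducible curve
\[
Z_n=\{(z,y):(g_nz,\sigma_ng_ny)\in Z\},
\]
which contains the point $(0,\iota_n^{-1}(0))$. This point tends to the origin. We must show that $Z_n$ is the diagonal for some $n$.

By \eqref{SYM} and the oddness of $v_n$, we have $v_n(z,s_ny)=-v_n(y,s_n^{-1}z)$. Therefore
\begin{equation}\label{DW}
\partial_zW_n=\partial_1v_n(z,s_ny),\qquad\partial_yW_n=-\partial_1v_n(y,s_n^{-1}z).
\end{equation}

\smallskip
\noindent\emph{Step 2: the restriction to the diagonal is small.} Let $\Phi_n(z)=W_n(z,z)$. Let $H$ be the set of points within hyperbolic distance $2$ of the half-disc $\{\Re z\le0\}$. It is star-shaped about $0$, and its closure in $\Dc$ does not contain $1$. By \eqref{DW}, \eqref{CONTRACT} and \eqref{HOLDER},
\[
|\Phi_n'(z)|=\big|\partial_1v_n(z,s_nz)-\partial_1v_n(z,s_n^{-1}z)\big|\le o(1)\,\ell(z)\qquad\text{on }H .
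\]
The same bound holds on $\{|z-1|\ge\delta\}$ for each fixed $\delta>0$. For large $n$, it follows that $\Phi_n$ extends continuously to the left half of $\partial\D$. Also $\Phi_n(0)\to0$, because $W_n(0,\iota_n^{-1}(0))=0$ and $\partial_yW_n$ is uniformly bounded near the origin. Integrating along radii gives
\begin{equation}\label{SMALL}
\sup_H|\Phi_n|\to0 .
\end{equation}

For $z\in H$ and $|\zeta|,|\eta|\le1/2$, define $R_{n,z}$ by
\begin{equation}\label{LOCAL}
W_n(h_z\zeta,h_z\eta)=\Phi_n(z)+A_{g_nh_z}(\zeta)-A_{g_nh_z}(\eta)+R_{n,z}(\zeta,\eta).
\end{equation}
Then $R_{n,z}(0,0)=0$, and by \eqref{DW},
\[
\partial_\zeta R_{n,z}=\partial_1(v_n\circ h_z)\big(\zeta,h_z^{-1}s_nh_z\eta\big)-\partial_1(v_n\circ h_z)(\zeta,1).
\]
There is a similar formula for $\partial_\eta R_{n,z}$, with $s_n^{-1}$ in place of $s_n$. For $z\in H$, the map $h_z^{-1}$ fixes $1$ and has derivative $O(1-|z|)$ in a fixed neighborhood of $1$. So \eqref{CONTRACT} and \eqref{HOLDER} give two statements, both uniform in $\zeta$ and $\eta$:
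\begin{itemize}
\item[(a)] $R_{n,z}\to0$ as $n\to\infty$, uniformly for $z\in H$;
\item[(b)] for each fixed large $n$, $R_{n,z}\to0$ as $|z|\to1$ in $H$.
\end{itemize}

\smallskip
\noindent\emph{Step 3: following $Z_n$ to the boundary.} We claim that there is $c>0$ with the following property. For all large $n$ and all $\xi$ in the left half of $\partial\D$, there is a path in $H$ from $0$ to $\xi$ along which
\begin{equation}\label{GOOD}
|(A^1_{g_nh_z})'(0)|=(1-|z|^2)\,|(A^1_{g_n})'(z)|\ge c .
\end{equation}
Indeed, by compactness of the family $A_k$ and by \eqref{LEAF}, every point of $\D$ is the center of a circle of hyperbolic radius between $1$ and $2$ on which \eqref{GOOD} holds, with a uniform $c$. Choose centers at unit spacing along the radius to $\xi$. Consecutive circles then meet. Since $A_{g_n}\to A_g$ and $(A^1_g)'(0)\ne0$, we can join $0$ to the first circle, after decreasing $c$. This proves the claim.

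By compactness again, there is $\rho\in(0,1/2)$ such that
\[
|(A^1_k)'(\zeta)-(A^1_k)'(0)|\le c/2\qquad\text{for all }k\in G\text{ and }|\zeta|\le\rho .
\]
Let $z$ lie on one of the paths just constructed, and let $n$ be large. Apply Rouch\'e's theorem to the first component of \eqref{LOCAL}, using \eqref{SMALL} and (a). For each $|\zeta|<\rho/2$, the equation $W^1_n(h_z\zeta,h_z\eta)=0$ has exactly one root $\eta=\eta_{n,z}(\zeta)$ in $|\eta|<\rho$. This root is simple, and
\begin{equation}\label{NEAR}
\eta_{n,z}(\zeta)-\zeta\to0\quad\text{as }n\to\infty,\qquad\text{uniformly in }z\text{ and }\zeta .
\end{equation}

The roots describe smooth sheets of $\{W_n^1=0\}$. By uniqueness, the sheets at nearby points of the path agree on their overlap. The sheet at $z=0$ contains the point $(0,\iota_n^{-1}(0))$ of $Z_n$. Hence all the sheets lie in $Z_n$, and \emph{both} components of $W_n$ vanish on them.

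\smallskip
\noindent\emph{Step 4: conclusion.} Suppose that $\Phi_n\not\equiv0$ for infinitely many $n$. For each such large $n$, (F4) gives a point $\xi_n$ in the left half of $\partial\D$ with $a_n=\Phi_n(\xi_n)\neq0$. Keep $n$ fixed and let $z\to\xi_n$ along the path. Along a subsequence, $\Gamma g_nh_z\to\Gamma k_n$ and $\eta_{n,z}\to\eta_n$. By \eqref{LOCAL} and (b),
\[
A_{k_n}(\eta_n(\zeta))-A_{k_n}(\zeta)=a_n,\qquad|\zeta|<\rho/2 .
\]
In particular $\eta_n(\zeta)\neq\zeta$, and the difference quotient of $A_{k_n}$ between $\zeta$ and $\eta_n(\zeta)$ lies on the complex line $\C a_n\subset\C^2$.

Now let $n\to\infty$ along a subsequence on which $\Gamma k_n\to\Gamma k$ and the lines $\C a_n$ converge. By \eqref{NEAR}, the difference quotients tend to $A_k'(\zeta)$. So $A_k'$ takes its values in a single complex line on the disc $|\zeta|<\rho/2$. This contradicts Lemma \ref{INDEP}.

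Therefore $\Phi_n\equiv0$ for all large $n$. By uniqueness of the root, the sheet at $z=0$ is then a piece of the diagonal. Since $Z_n$ is irreducible, it is the diagonal, and $Z$ is the graph of $\sigma_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $a\in\R^2$. The analytic set $\{u=a\}\subset\Omega$ is a locally finite union of points and curves. By Theorem \ref{GRAPH}, each curve is the graph of an orientation-reversing isometry $\sigma$ with $u\circ\sigma=-u$. If this graph meets the diagonal, then $\sigma$ has a fixed point. In that case $\sigma$ is the reflection in a geodesic, the intersection is that geodesic, and $a=-a$.

So for $a\ne0$, the real fiber is discrete in $\D$. For $a=0$, it is a $\Gamma$-invariant, locally finite union of points and axes of such reflections. Since $X$ is compact, the points project to a finite set and the axes project to finitely many closed geodesics.
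\end{proof}

\begin{proof}[Proof of Corollary \ref{PERSIST}]
Clearly (2) implies (1). If (1) holds, then by Theorem \ref{MAIN} the arc $S$ lies in a finite union of mirrors. Distinct geodesics cross transversally and $S$ is smooth, so $S$ lies in one mirror. This is (3).

Assume (3), and let $\phi$ be an eigenfunction that is odd across the mirror. The isometries $h$ of $\D$ with $\phi\circ h=\pm\phi$ form a closed group $\Gamma^*$ containing $\Gamma$, and the sign is a character $\chi$ of $\Gamma^*$. The Lie algebra of $\Gamma^*$ is invariant under the lattice $\Gamma$, so it is either zero or the whole Lie algebra of $G$. In the second case $|\phi|$ would be constant, which is impossible. Hence $\Gamma^*$ is discrete.

The smooth functions $v$ with $v\circ h=\chi(h)v$ for all $h\in\Gamma^*$ therefore form an infinite-dimensional space. They descend to $X$, and the space is preserved by the spectral projections of the Laplacian. So it contains infinitely many independent eigenfunctions, all of which vanish on the mirror.
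\end{proof}

\end{document}
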